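\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\BB{{\mathbb B}}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\cS{{\mathcal S}}
\def\trho{\tilde\rho}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Images of strongly pseudoconvex domains]
{Biholomorphic Images of Strongly Pseudoconvex \\
Domains with $C^2$ Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded domain in $\CC^n$ with $C^2$ boundary is strongly pseudoconvex whenever it is biholomorphic to a bounded strongly pseudoconvex domain with $C^2$ boundary. The biholomorphic map then extends to a $C^{1,1/2}$ diffeomorphism of the closures, and this exponent is sharp. This answers questions of Forn{\ae}ss/Wold [FOW] and Zimmer [ZIM], and gives Fefferman's mapping theorem for $C^2$ boundaries. If the image has only a Lipschitz boundary, the map extends to a bi-H\"older homeomorphism. The proof starts from the strong convergence argument of Kim/Ma [KMA].
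\end{abstract}

\subjclass[2020]{Primary: 32H40; Secondary: 32T15, 32F45}

\maketitle

\section{Introduction}

This article is devoted to the following theorem. It shows that strong pseudoconvexity is a biholomorphic invariant of bounded domains with $C^2$ boundary, which is the class in which the notion is defined.

\begin{theorem} \label{T:main}
Let $D \subset \CC^n$, $n \ge 2$, be a bounded strongly pseudoconvex domain with $C^2$ boundary, and let $f$ be a biholomorphic map of $D$ onto a bounded domain $\Omega \subset \CC^n$.
\begin{itemize}
\item[(1)] If $\partial\Omega$ is Lipschitz, then $f$ extends to a homeomorphism of $\overline D$ onto $\overline\Omega$, and $f$ and $f^{-1}$ are H\"older continuous.
\item[(2)] If $\partial\Omega$ is $C^2$, then $\Omega$ is strongly pseudoconvex.
\item[(3)] If $\partial\Omega$ is $C^2$, then $f \in C^{1,1/2}(\overline D)$ and $f^{-1} \in C^{1,1/2}(\overline\Omega)$.
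\end{itemize}
\end{theorem}

The exponent $1/2$ cannot be raised, even when $D$ is a ball; see Example \ref{E:sharp}.

Two lines of work lead to this theorem. In the first, both domains are assumed to be strongly pseudoconvex. H\"older continuity of $f$ with exponent $1/2$ goes back to Henkin [HEN] and others in the early 1970s. In 1974 Fefferman [FEF] proved that $f$ is smooth up to the boundary if the boundaries are smooth. For boundaries of class $C^m$ with $m>2$, Pinchuk and Khasanov [PIK] showed that essentially at most one derivative is lost, and Khurumov [KHU] reduced the loss to one half. We understand that Khurumov announced the case $m=2$ as well, but we know of no published proof. Sukhov [SUK] returned to $C^2$ boundaries in 2022 and reached H\"older exponents below $1$. To our knowledge, even the Lipschitz continuity of $f$ had not been established for $m=2$.

In the second line, nothing is assumed about the Levi form of $\Omega$. Bell's theorem [BEL] of 1981 gives (2) when both boundaries are $C^\infty$. Forn{\ae}ss and Wold [FOW, Question 4.5] asked whether (2) holds when $D$ is the ball. Zimmer [ZIM, Section 1.1] posed the question for general $D$ and answered it for convex $\Omega$ with $C^{2,\alpha}$ boundary. In 2026, Qin [QIN] proved that a bounded pseudoconvex domain with $C^{2,\alpha}$ boundary is strongly pseudoconvex if its squeezing function tends to $1$, which removes the convexity. That criterion is false for $C^2$ boundaries, by the main example of [FOW]. As for (1), continuous extension was known under extra hypotheses on $\Omega$, such as convexity [BRG] or a lower bound for the Kobayashi metric [BHZ]. Here such a bound is part of the conclusion.

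Our starting point is the argument by which Kim and Ma [KMA, Lemma 5.3] obtained strong convergence of a scaling sequence in the Hilbert ball. They control a self-map $G$ of the ball by applying the Schwarz lemma to the scalar slices $\zeta \mapsto \langle G(\zeta x), x\rangle$, and then recover all of $G$ from the Hermitian structure. We use this idea twice. With a holomorphic parameter added, it shows that inward translations of $\Omega$ strictly contract the Kobayashi metric, and this leads to (1). In infinitesimal form it becomes a linear statement about vector fields. We can then apply it to the \emph{difference} between the normal translations of $\Omega$ and of $D$. This difference decays like a power of the scale, although the scaled domains approach the ball at no definite rate. The power decay gives (2), and it starts an iteration that ends in (3).

Section 2 fixes the notation and lists the known results that we need. Section 3 proves H\"older continuity, and Section 4 compares the two translations. Section 5 completes the proof, and Section 6 discusses sharpness.

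\section{Terminology}

We write $\Delta$ for the unit disc, $\BB$ for the unit ball of $\CC^n$, and $B(p,r)$ for a Euclidean ball. Points of $\CC^n$ are written $z=(z',z_n)$, and $e_n=(0',1)$. For a domain $M$, the symbols $\delta_M$, $k_M$ and $d_M$ denote the distance to the boundary, the Kobayashi metric and the Kobayashi distance. A {\it disc} in a set $M$ is a holomorphic map $\psi:\Delta\to M$, and $\psi(0)$ is its {\it center}. We write $A\lesssim B$ if $A \le CB$ with a constant independent of the points and scales involved, and $A \asymp B$ if also $B\lesssim A$.

For a real function $\rho$ we put $\partial\rho(z)v=\sum \rho_j(z)v_j$, where $\rho_j=\partial\rho/\partial z_j$. A bounded domain with a $C^2$ defining function $\rho$ is {\it strongly pseudoconvex} if $\sum\rho_{j\bar k}(p)v_j\bar v_k>0$ for all boundary points $p$ and all $v \ne 0$ with $\partial\rho(p)v=0$. One may then take $\rho$ strictly plurisubharmonic near the closure. The class $C^{1,1/2}$ consists of the maps whose first derivatives are H\"older continuous with exponent $1/2$.

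A {\it geodesic pair} of $M$ is a disc $\varphi$ in $M$ together with a holomorphic map $\pi:M\to\Delta$ such that $\pi\circ\varphi$ is the identity. We then call $\varphi$ a {\it geodesic}.

We shall use the following results.
\begin{itemize}
\item[(A)] ([GRA]; see also [BAB].) If $D$ is as in Theorem \ref{T:main}, with defining function $\rho$, then
$$
k_D(z;v)\gtrsim \frac{|\partial\rho(z)v|}{\delta_D(z)}+\frac{|v|}{\delta_D(z)^{1/2}} .
$$
In particular $d_D(z_0,z)\ge c\log(1/\delta_D(z))-C$ for fixed $z_0$ and some $c>0$, and $d_D$ is complete.
\item[(B)] ([DFW], [DGZ].) If moreover $z_j\to\partial D$, there are injective holomorphic maps $\sigma_j:D\to\BB$ and numbers $s_j\to1$ with $\sigma_j(z_j)=0$ and $\sigma_j(D)\supset s_j\BB$.
\item[(C)] ([HAR].) A bounded pseudoconvex domain $M$ with Lipschitz boundary carries a plurisubharmonic function $u$ with $-u\asymp\delta_M^{\,\eta}$ for some $\eta>0$.
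\item[(D)] ([LEM]; see [JAP, Chapter 11].) Any two points of a bounded convex domain lie on a geodesic.
\end{itemize}
We also use two classical lemmas. By the {\it Hopf lemma}, a negative subharmonic function $u$ on a bounded domain $M$ with $C^2$ boundary satisfies $-u\gtrsim\delta_M$. By the {\it Hardy--Littlewood lemma}, a function on a bounded Lipschitz domain $M$ whose gradient is $O(\delta_M^{\alpha-1})$, $0<\alpha\le1$, is H\"older continuous with exponent $\alpha$.

From now on $D$, $\Omega$ and $f$ are as in Theorem \ref{T:main}, and $g=f^{-1}$. Since $\Omega$ is biholomorphic to $D$, it is pseudoconvex, $d_\Omega$ is complete, and (B) holds for $\Omega$.

\section{Localization and H\"older Continuity} \label{S:holder}

In this section $\partial\Omega$ is Lipschitz.

\subsection{A Convergence Lemma}
The next lemma and its proof are adapted from [KMA, Lemma 5.3]. The new feature is the parameter $\tau$.

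\begin{lemma} \label{L:km}
Let $\Sigma\subset\CC$ be a domain containing $1$. Let $G_j:\Sigma\times\Delta\to\BB$ be holomorphic, with $G_j(1,0)=0$ and $\partial_\zeta G_j(1,0)=a_jx_j$, where $|x_j|=1$ and $a_j\to1$. Then $G_j(\tau,\zeta)-\zeta x_j\to0$ locally uniformly on $\Sigma\times\Delta$.
\end{lemma}

\begin{proof}
Put $u_j=\langle G_j,x_j\rangle$, and let $u$ be a subsequential limit. It maps $\Sigma\times\Delta$ into $\Delta$, so $|\partial_\zeta u(\tau,0)|\le1$. Since $\partial_\zeta u(1,0)=1$, the maximum principle gives $\partial_\zeta u(\tau,0)\equiv1$. By the Schwarz--Pick lemma, $u(\tau,\zeta)\equiv\zeta$. Hence the whole sequence $u_j$ tends to $\zeta$.

The orthogonal part $h_j=G_j-u_jx_j$ satisfies $|h_j|^2\le1-|u_j|^2$. Let $\tau$ range over a compact set, and let $\lambda<1$. Then $|h_j|^2\le1-\lambda^2+o(1)$ for $|\zeta|=\lambda$, and hence for $|\zeta|\le\lambda$. Now let $\lambda\to1$.
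\end{proof}

\subsection{Contraction along Inward Rays}
Let $R$ be the diameter of $\Omega$. Given $0<a<\min(1,R)$, call a pair $(p,\nu)$ with $p\in\partial\Omega$ and $|\nu|=1$ {\it admissible} if
\begin{equation} \label{eq:cone}
B(w+t\nu,at)\subset\Omega
\quad\text{for all } w\in\overline\Omega\cap B(p,a),\ 0<t<a .
\end{equation}
By the Lipschitz condition we can fix $a$ so that every boundary point belongs to an admissible pair, and every point of $\Omega$ near $\partial\Omega$ has the form $p+t\nu$ with $(p,\nu)$ admissible and $0<t<a$. For admissible pairs and $0<t<a$,
\begin{equation} \label{eq:ray}
at\le\delta_\Omega(p+t\nu)\le t,\qquad k_\Omega(p+t\nu;\nu)\le 1/(at).
\end{equation}

Fix $o\in\Omega$. For some $\eta>0$ we have
\begin{equation} \label{eq:dist}
\delta_D(g(w))\lesssim\delta_\Omega(w)^\eta,\qquad
\delta_\Omega(f(z))\lesssim\delta_D(z)^\eta .
\end{equation}
The first inequality follows from (C) and the Hopf lemma on $D$. The second follows from (A), because \eqref{eq:ray} gives $d_\Omega(o,w)\le C+a^{-1}\log(1/\delta_\Omega(w))$. By (A) and the first inequality, there is $b>0$ such that
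\begin{equation} \label{eq:speed}
d_\Omega(o,w)\ge 2b\log_2(1/\delta_\Omega(w))-C .
\end{equation}

\begin{lemma} \label{L:contr}
There are $0<\kappa<1$ and $0<t_0<a/4$ with the following property. Let $(p,\nu)$ be admissible, let $0<t\le t_0$, and suppose that $d_\Omega(p+2t\nu,p+4t\nu)\ge b$. Then every disc $\psi$ in $\Omega\cap B(p,a)$ with center $p+t\nu$ satisfies
$$
k_\Omega(p+2t\nu;\psi'(0))\le1-\kappa .
$$
\end{lemma}

\begin{proof}
The left side is at most $1$, since $\psi+t\nu$ is a disc in $\Omega$. Suppose that it tends to $1$ for some $p_j,\nu_j,t_j,\psi_j$ as in the statement with $t_j\to0$. Choose $\sigma_j:\Omega\to\BB$ by (B) for the points $p_j+2t_j\nu_j$. The domain $\Sigma=\bigcup_{0<s<4}\{\tau:|\tau-s|<as\}$ contains $1$ and $3$. By \eqref{eq:cone}, the maps
$$
G_j(\tau,\zeta)=\sigma_j(\psi_j(\zeta)+\tau t_j\nu_j)
$$
are defined on $\Sigma\times\Delta$. We have $G_j(1,0)=0$. Since $\sigma_j(\Omega)\supset s_j\BB$,
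$$
1\ge|\partial_\zeta G_j(1,0)|\ge s_j\,k_\Omega(p_j+2t_j\nu_j;\psi_j'(0))\to1 .
$$
Lemma \ref{L:km} gives $\sigma_j(p_j+4t_j\nu_j)=G_j(3,0)\to0$. Applying $\sigma_j^{-1}$ on $s_j\BB$, we get $d_\Omega(p_j+2t_j\nu_j,p_j+4t_j\nu_j)\to0$, a contradiction.
\end{proof}

The use of contraction rates along inward rays to detect the shape of the boundary is due to Zimmer [ZIM], who treated convex domains. We measure the discs in $\Omega$ by
$$
\ell(w)=\sup_\psi|\psi'(0)|,\qquad
\omega(w)=\sup_\psi\max_{|\zeta|\le1/2}|\psi(\zeta)-w| ,
$$
where $\psi$ runs over the discs in $\Omega$ with center $w$. Thus $\ell(w)\le R$ and $|v|\le\ell(w)k_\Omega(w;v)$. Put $c_*=a/(2R)$. By the Schwarz lemma, every disc $\psi$ in $\overline\Omega$ satisfies $|\psi(c_*\zeta)-\psi(0)|<a/2$ on $\Delta$.

\begin{lemma} \label{L:gap}
There are $\epsilon_0,\gamma>0$ with the following property. If $(p,\nu)$ is admissible and $\omega(p+t_1\nu)\le\epsilon_0$ for some $0<t_1\le t_0$, then
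$$
\ell(p+t\nu)\le C(t_1)\,t^\gamma\qquad(0<t\le t_1),
$$
where $C(t_1)$ does not depend on $(p,\nu)$.
\end{lemma}

\begin{proof}
Choose $0<\lambda<1$ and $\gamma>0$ with $\lambda^{-1}(1-\kappa)^{ab}=2^{-\gamma}$. Let $\psi$ be a disc in $\Omega$ with center $p+t\nu$, where $t\le t_1$. Then $\psi(c_*\zeta)+(t_1-t)\nu$ is a disc in $\Omega$ with center $p+t_1\nu$. So $|\psi-\psi(0)|$ is at most $\epsilon_0$ for $|\zeta|\le c_*/2$, and at most $R$ on $\Delta$. By the three circles theorem we can fix $\epsilon_0$, depending only on $a$, $R$ and $\lambda$, so that this forces $\psi(\lambda\Delta)\subset B(p,a)$.

The disc $\psi(\lambda\zeta)$ can therefore be translated along $\nu$, which gives
\begin{equation} \label{eq:mono}
\ell(p+t\nu)\le\lambda^{-1}\ell(p+t'\nu)\qquad(0<t\le t'\le t_1).
\end{equation}
Put $w_m=p+2^{-m}t_1\nu$. If $m \ge 1$ and $d_\Omega(w_m,w_{m-1})\ge b$, then Lemma \ref{L:contr} gives the better bound $\ell(w_{m+1})\le\lambda^{-1}(1-\kappa)\ell(w_m)$.

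The numbers $d_\Omega(w_m,w_{m-1})$, $1\le m\le N$, are at most $1/a$ by \eqref{eq:ray}. Their sum is at least $2bN-C(t_1)$ by \eqref{eq:speed}. Hence at least $abN-C(t_1)$ of them are $\ge b$. It follows that $\ell(w_N)\le C(t_1)2^{-\gamma N}$, and \eqref{eq:mono} covers the intermediate values of $t$.
\end{proof}

\begin{proposition} \label{P:holder}
There is an irrational number $\alpha\in(0,1/2)$ such that $\ell(f(z))\lesssim\delta_D(z)^\alpha$ on $D$, and such that $f$ and $g$ are H\"older continuous with exponent $\alpha$.
\end{proposition}

\begin{proof}
Let $Q$ be the set of centers of those discs $\psi$ in $\partial\Omega$ for which $\max_{|\zeta|\le1/2}|\psi(\zeta)-\psi(0)|\ge\epsilon_0$. By Montel's theorem $Q$ is compact. If $w_j\to p\in\partial\Omega$ and $\omega(w_j)>\epsilon_0$, then $p\in Q$. Indeed, a limit of discs in $\Omega$ with centers $w_j$ lies in $\partial\Omega$, since $d_\Omega$ is complete.

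Let $\psi$ be any disc in $\partial\Omega$ with $\psi'(0)\ne0$, and take an admissible pair $(p,\nu)$ with $p=\psi(0)$. The discs $\psi(c_*\zeta)+t\nu$ show that $\ell(p+t\nu)\ge c_*|\psi'(0)|$. By Lemma \ref{L:gap}, $\omega(p+t\nu)>\epsilon_0$ for all $t\le t_0$, so $p\in Q$. After reparametrizing, we see that $\psi(\zeta)\in Q$ for every disc $\psi$ in $\partial\Omega$ and every $\zeta$ with $\psi'(\zeta)\ne0$.

Suppose that $Q\ne\emptyset$, and take $p\in Q$ of largest norm. It is the center of a nonconstant disc $\psi$ in $\partial\Omega$. By the maximum principle the open set $\{|\psi|>|p|\}$ is nonempty, so it contains a point where $\psi'\ne0$. This contradicts the choice of $p$. Hence $Q=\emptyset$, and $\omega\le\epsilon_0$ near $\partial\Omega$.

Lemma \ref{L:gap} now applies to all admissible pairs with one value of $t_1$. Thus $\ell\lesssim\delta_\Omega^\gamma$, and \eqref{eq:dist} gives the first assertion for all small $\alpha$. Finally,
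$$
|f'(z)|\le\frac{\ell(f(z))}{\delta_D(z)}\lesssim\delta_D(z)^{\alpha-1},\qquad
|g'(w)|\lesssim\frac{\delta_D(g(w))^{1/2}}{\delta_\Omega(w)}\lesssim\delta_\Omega(w)^{\eta/2-1},
$$
by (A) and \eqref{eq:dist}. The Hardy--Littlewood lemma completes the proof.
\end{proof}

\section{Scaling Maps and Inward Vector Fields} \label{S:scaling}

\subsection{The Scaling Maps and Their Geodesics}
Fix a point of $\partial D$. After a quadratic change of local coordinates, it is the origin and $D$ has a local defining function
$$
\rho(z)=-\re z_n+|z|^2+o(|z|^2).
$$
We use these coordinates until the end of Section 5.1, and we write $\delta$ for the distance to $\partial D$ in them. Let $D'$ be the intersection of $D$ with a small ball about $0$. It is a bounded convex domain.

For $\xi\in\partial D$ near $0$, let $T_\xi$ be the inner unit normal, and choose a unitary map $U_\xi$ with $U_\xi e_n=T_\xi$. We use Pinchuk's scaling in the form
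$$
\Lambda_r y=(ry',r^2y_n),\qquad A_{\xi,r}(y)=\xi+U_\xi\Lambda_ry,\qquad D_{\xi,r}=A_{\xi,r}^{-1}(D').
$$
Put $H(y)=\re y_n-|y'|^2$ and $\cS=\{H>0\}$. As $(\xi,r)\to(0,0)$, Taylor's formula gives $r^{-2}\rho\circ A_{\xi,r}\to-H$ locally uniformly on $\CC^n$, and $r^{-2}\delta\circ A_{\xi,r}\to H$ locally uniformly on $\cS$. If the ball defining $D'$ is small enough, it also gives
\begin{equation} \label{eq:outer}
D_{\xi,r}\subset\{\re y_n>|y'|^2/4\}.
\end{equation}

The Cayley map $y=(x',1+x_n)/(1-x_n)$ takes $\BB$ onto $\cS$ and $0$ to $e_n$. We call $x$ the {\it ball coordinate}. In it, $H=(1-|x|^2)/|1-x_n|^2$. The geodesics of $\cS$ parametrize its intersections with complex lines. They are bounded unless the line is parallel to $e_n$.

The metric $k_\cS$ is Hermitian. If $(\varphi,\pi)$ is a geodesic pair of $\cS$, then the functional $\pi'(\varphi(\zeta))$ attains its norm for this metric at $\varphi'(\zeta)$. So it is a nonzero multiple of the inner product with $\varphi'(\zeta)$ in that metric. In particular, if $\varphi(\zeta)=\zeta x$ in the ball coordinate, with $|x|=1$, then $\pi'(\zeta x)v=\langle v,x\rangle$.

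The second half of the next lemma says that nearly tangential geodesics are small. For smoother boundaries, results of this kind go back to Huang [HUA].

\begin{lemma} \label{L:geod}
Let $(\xi_j,r_j)\to(0,0)$, and let $(\varphi_j,\pi_j)$ be geodesic pairs of $D_{\xi_j,r_j}$ such that $\varphi_j(0)$ converges in $\cS$. Then a subsequence converges locally uniformly to a geodesic pair $(\varphi,\pi)$ of $\cS$. If $\varphi$ is bounded, then there is $C$ such that
$$
A_{\xi_j,r_j}(\varphi_j(\Delta))\subset B(\xi_j,Cr_j)
$$
for all large $j$ in this subsequence.
\end{lemma}

\begin{proof}
The domain on the right of \eqref{eq:outer} is biholomorphic to $\BB$, so a subsequence of $\varphi_j$ converges to a disc in $\overline\cS$. By the maximum principle this disc lies in $\cS$. Montel's theorem applies to $\pi_j$, and the first assertion follows.

Put $\lambda=\tanh2$. We claim that there are a neighborhood $V$ of $0$ and a constant $C_1$ such that every geodesic $\psi$ of $D'$ with center $z\in V$ satisfies
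\begin{equation} \label{eq:down}
\max_{|\zeta|\le\lambda}|\psi(\zeta)-z|\le C_1\delta(z)^{1/2},\qquad
\min_\pm\delta(\psi(\pm\lambda))<\delta(z)/4 .
\end{equation}
Consider any sequence of geodesics with centers $z\to0$. Write $z=\xi+r^2T_\xi$ with $r^2=\delta(z)$, and scale by $A_{\xi,r}$. By the first assertion, a subsequence converges to a geodesic that reads $\zeta\mapsto\zeta x$ in the ball coordinate. The limit is bounded for $|\zeta|\le\lambda$. One of the numbers $|1\mp\lambda x_n|$ is at least $1$, so $H\le1-\lambda^2<1/4$ at one of the points $\pm\lambda x$. Thus no sequence can violate \eqref{eq:down} with $z \to 0$ and $C_1\to\infty$, which proves the claim.

Now let $\varphi$ be bounded, and put $\psi_j=A_{\xi_j,r_j}\circ\varphi_j$. Since $H(\varphi(\zeta))\to0$ as $|\zeta|\to1$, there is an integer $m_0$ such that $\delta(\psi_j(\zeta))<\delta(\psi_j(0))$ for $|\zeta|=\tanh2m_0$ and large $j$. For $|\zeta|\le\tanh2m_0$ we have $|\psi_j-\xi_j|\lesssim r_j$ and $\delta(\psi_j)\lesssim r_j^2$.

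Fix an angle $\vartheta$, and put $z_m=\psi_j(e^{i\vartheta}\tanh2m)$. For some $1\le m\le m_0$ we have $\delta(z_m)\le\delta(z_{m-1})$. Reparametrize $\psi_j$ so that $z_{m-1},z_m,z_{m+1}$ correspond to $-\lambda,0,\lambda$. By \eqref{eq:down}, $\delta(z_{m+1})<\delta(z_m)/4$, and the arc from $z_m$ to $z_{m+1}$ stays within $C_1\delta(z_m)^{1/2}$ of $z_m$. We repeat this with $m+1,m+2,\ldots$. The displacements add up to at most $2C_1\delta(z_m)^{1/2}\lesssim r_j$, so the points never leave $V$ when $j$ is large. The bound is independent of $\vartheta$, and the lemma follows.
\end{proof}

\subsection{A Normal Family Theorem for Vector Fields}
Call a holomorphic function $u$ on $\Delta$ a {\it generator} if
$$
u(\zeta)=u(0)-\overline{u(0)}\,\zeta^2-\zeta P(\zeta)\quad\text{with } \re P\ge0 .
$$
Generators form a convex cone that is closed under locally uniform limits. Since $P(0)=-u'(0)$, a family of generators with $u(0)$ and $u'(0)$ bounded is locally bounded. If $u$ and $-u$ are both generators, then $P$ is an imaginary constant.

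Suppose that holomorphic self-maps of $\Delta$ have the locally uniform expansion $\zeta+tu(\zeta)+o(t)$ as $t\downarrow0$. Then $u$ is a generator. Indeed, after composition with M\"obius maps they fix $0$ and have the expansion $\zeta+t(u(\zeta)-u(0)+\overline{u(0)}\zeta^2)+o(t)$, and the Schwarz lemma applies.

We say that a holomorphic vector field $W:D'\to\CC^n$ is {\it inward} on an open set $G\subset D'$ if its {\it slice}
$$
\zeta\mapsto\pi'(\varphi(\zeta))\,W(\varphi(\zeta))
$$
is a generator for every geodesic pair $(\varphi,\pi)$ of $D'$ with $\varphi(\Delta)\subset G$. Here $\pi$ takes over the role of the inner product in [KMA]. Such slices were used in [BCD] to study semigroups on strongly convex domains.

The fields that are inward on $G$ form a convex cone. Let $S_t:G\to D'$ be holomorphic maps with $S_t(z)=z+tW(z)+o(t)$ locally uniformly as $t\downarrow0$. Then $W$ is inward on $G$, as we see from the maps $\pi\circ S_t\circ\varphi$.

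For a given $\xi$ we define the scaled field
$$
W^r(y)=r^2\Lambda_r^{-1}U_\xi^{-1}W(A_{\xi,r}(y)).
$$
Its slices are $r^2$ times those of $W$, and the constant field $T_\xi$ scales to $e_n$. Let $K\subset\cS$ be the closed ball of radius $1/4$ about $e_n$, and let $\|\cdot\|_K$ be the supremum norm on $K$. We write $\aut(\cS)$ for the Lie algebra of infinitesimal automorphisms of $\cS$. In the ball coordinate it consists of the fields $v+Jx-\langle x,v\rangle x$, with $v\in\CC^n$ and $J$ skew-Hermitian.

\begin{lemma} \label{L:normal}
Let $(\xi_j,r_j)\to(0,0)$. Let $W_j$ be inward on $D'\cap B(\xi_j,\sqrt{r_j})$, and suppose that $\|W_j^{r_j}\|_K$ is bounded. Then a subsequence of $W_j^{r_j}$ converges locally uniformly on $\cS$ to a field $Z$. In the ball coordinate, $\langle Z(\zeta x),x\rangle$ is a generator for every unit vector $x$. If $-Z$ also has this last property, then $Z\in\aut(\cS)$.
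\end{lemma}

\begin{proof}
Write $Z_j=W_j^{r_j}$. Suppose that $|Z_j(y_j)|\to\infty$ along a subsequence, with $y_j\to y\in\cS$. Choose $q_1,\ldots,q_n$ in the interior of $K$ so that the vectors $q_m-y$ are linearly independent and none is parallel to $e_n$. Fix $m$. By (D) there are geodesic pairs of $D_{\xi_j,r_j}$ with $\varphi_j(0)=q_m$ and $\varphi_j(\zeta_j)=y_j$. The points $\zeta_j$ stay in a compact subset of $\Delta$, since the Kobayashi distances from $q_m$ to $y_j$ are bounded.

By Lemma \ref{L:geod} we may assume that these pairs converge, and the limit geodesic is bounded. The same lemma then shows that the slices of $Z_j$ along $\varphi_j$ are generators for large $j$. They are bounded on a fixed neighborhood of $0$, and hence at $\zeta_j$. So $\pi_j'(y_j)Z_j(y_j)$ is bounded. The functionals $\pi_j'(y_j)$ converge to a nonzero multiple of the $k_\cS$-inner product with $q_m-y$. These $n$ limits are linearly independent, so $Z_j(y_j)$ is bounded. This contradiction shows that $Z_j$ is locally bounded, and we may assume $Z_j\to Z$.

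Every bounded geodesic of $\cS$ with center $e_n$ is in the same way a limit of geodesics of $D_{\xi_j,r_j}$. Hence $\langle Z(\zeta x),x\rangle$ is a generator for all unit vectors $x$ that are not multiples of $e_n$, and by continuity for all $x$.

Suppose that the same holds for $-Z$. Expand $Z=\sum Z^{(m)}$ into homogeneous polynomials in the ball coordinate, and put $v=Z^{(0)}$. Comparing powers of $\zeta$ gives, for all $x \in \CC^n$,
$$
\re\langle Z^{(1)}(x),x\rangle=0,\qquad
\langle Z^{(2)}(x)+\langle x,v\rangle x,\,x\rangle=0,
$$
and $\langle Z^{(m)}(x),x\rangle=0$ for $m\ge3$. A holomorphic map $F$ with $\langle F(x),x\rangle\equiv0$ vanishes, as we see by differentiating in $\bar x$. Thus $Z\in\aut(\cS)$.
\end{proof}

\subsection{Comparison of the Normal Translations}
The algebra $\aut(\cS)$ has the standard grading $\mathfrak g_{-2}\oplus\cdots\oplus\mathfrak g_2$, in which the pull-back $\Lambda_\theta^*$ acts on $\mathfrak g_m$ by $\theta^m$, and $\mathfrak g_{-2}=i\RR e_n$. It has finite dimension. Hence there is $C_0$ such that, if $iY\in\aut(\cS)$ and $\|Y\|_K\le1$, then some real number $c_Y$ satisfies
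\begin{equation} \label{eq:grade}
|c_Y|\le C_0,\qquad \|\theta^2\Lambda_\theta^*Y-c_Ye_n\|_K\le C_0\theta\quad(0<\theta\le1).
\end{equation}
We fix $0<\theta<1$ with $C_0\theta<\theta^{1/2}$. Note that $W^{\theta r}=\theta^2\Lambda_\theta^*W^r$.

\begin{lemma} \label{L:decay}
There is $\epsilon_1>0$ with the following property. Let $\xi \in \partial D$ with $|\xi|<\epsilon_1$, and let $0<r,\epsilon<\epsilon_1$. Suppose that the four fields $(\epsilon\pm i)X$ and $(\epsilon\pm i)T_\xi$ are inward on $D'\cap B(\xi,\sqrt r)$. Let $c\in\RR$, and put
$$
M=\|X^r-ce_n\|_K+\epsilon|c|/\epsilon_1 .
$$
Then there is $c'\in\RR$ with $|c'-c|\le C_0M$ and $\|X^{\theta r}-c'e_n\|_K\le\theta^{1/2}M$.
\end{lemma}

\begin{proof}
If $M=0$, take $c'=c$. Suppose that for every $j$ there is a counterexample with $1/j$ in place of $\epsilon_1$. We omit the index $j$ from its data, and put $Y_j=(X^r-ce_n)/M$, so that $\|Y_j\|_K\le1$. The two fields
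$$
(\epsilon\pm i)X+(\epsilon|c|\mp ic)T_\xi
=(\epsilon\pm i)(X-cT_\xi)+\epsilon(c+|c|)T_\xi
$$
are inward. After scaling and division by $M$ they become $(\epsilon\pm i)Y_j+O(1/j)e_n$, with $\epsilon\to0$. Apply Lemma \ref{L:normal} to both signs. A subsequence of $Y_j$ converges locally uniformly on $\cS$ to a field $Y$ with $iY\in\aut(\cS)$ and $\|Y\|_K\le1$. By \eqref{eq:grade}, the number $c'=c+Mc_Y$ satisfies the conclusion for large $j$, a contradiction.
\end{proof}

For the rest of the proof, $\partial\Omega$ is $C^2$. Let $\trho$ be a $C^2$ defining function of $\Omega$ on $\CC^n$. The Hopf lemma on $\Omega$, applied to the pull-back of a plurisubharmonic defining function of $D$, gives
\begin{equation} \label{eq:hopf}
\delta_\Omega(f(z))\lesssim\delta_D(z).
\end{equation}
By Proposition \ref{P:holder}, $f$ and $g$ extend to mutually inverse homeomorphisms of the closures. Let $\nu_\xi$ be the inner unit normal of $\Omega$ at $f(\xi)$, and put
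$$
X_\xi(z)=f'(z)^{-1}\nu_\xi,\qquad \beta=\alpha/2 .
$$
That translations give rise to automorphisms of a scaling limit is familiar from [BEP]. What we need is a rate of convergence, and we obtain it by an iteration of Campanato type.

\begin{proposition} \label{P:rate}
For $\xi \in \partial D$ near $0$ there are real numbers $c_\xi$ with $|c_\xi|\asymp1$ such that $\|X_\xi^r-c_\xi e_n\|_K\lesssim r^\beta$ for all small $r$, uniformly in $\xi$.
\end{proposition}

\begin{proof}
Put $G=D'\cap B(\xi,\sqrt r)$ and $p=f(\xi)$. By Proposition \ref{P:holder}, $f(G)\subset B(p,d)$ with $d=Cr^\beta$. Let $\epsilon=C_2r^\beta$. If $C_2$ is large and $r$ is small, the derivative of $\trho$ in the directions $(\epsilon\pm i)\nu_\xi$ is negative on $B(p,2d)$. Also $g$ maps $\Omega\cap B(p,2d)$ into $D'$. So for small $t>0$ the maps
$$
S_t(z)=g\big(f(z)+t(\epsilon\pm i)\nu_\xi\big)
$$
take $G$ into $D'$, and $(\epsilon\pm i)X_\xi$ is inward on $G$. In the same way the maps $z+t(\epsilon\pm i)T_\xi$ show that $(\epsilon\pm i)T_\xi$ is inward on $G$. Thus Lemma \ref{L:decay} applies for all $\xi$ near $0$ and all $r\le r_0$, with $r_0$ fixed.

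Take $r_*\in[\theta r_0,r_0]$, and put $r_k=\theta^{k-1}r_*$ for $k \ge 1$. Starting from $c_1=0$, the lemma produces real numbers $c_k$. With $E_k=\|X_\xi^{r_k}-c_ke_n\|_K$ and $C_3=C_2/\epsilon_1$, they satisfy
$$
E_{k+1}\le\theta^{1/2}(E_k+C_3r_k^\beta|c_k|),\qquad
|c_{k+1}-c_k|\le C_0(E_k+C_3r_k^\beta|c_k|).
$$
Since $\beta<1/2$, we can choose $L$ with $\theta^{1/2}(L+C_3)\le\theta^\beta L$. The numbers $m_k=\max\{|c_k|,E_k/(Lr_k^\beta)\}$ then satisfy $m_{k+1}\le(1+Cr_k^\beta)m_k$. The initial value $m_1$ is bounded independently of $\xi$ and $r_*$, because the sets $A_{\xi,r_*}(K)$ lie in a compact subset of $D$. So $m_k$ is uniformly bounded. Hence $c_k$ has a bounded limit $c_\xi$, and $\|X_\xi^{r_k}-c_\xi e_n\|_K\lesssim r_k^\beta$.

For two nearby values of $r_*$, the corresponding sets $A_{\xi,r_k}(K)$ overlap for every $k$. Evaluating $\langle X_\xi,T_\xi\rangle$ on the overlaps shows that the two limits agree. So $c_\xi$ does not depend on $r_*$, and the estimate holds for all $r\le r_0$.

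It remains to bound $|c_\xi|$ from below. The solution of $dy/d\tau=X_\xi^r(y)$, $y(0)=e_n$, exists and stays in $K$ for complex $\tau$ with $|\tau|<1/(4\|X_\xi^r\|_K)$. Its image under $f\circ A_{\xi,r}$ is $w+r^2\tau\nu_\xi$, where $w=f(\xi+r^2T_\xi)$. For small $r$ the point $w-2\delta_\Omega(w)\nu_\xi$ lies outside $\Omega$. Hence, by \eqref{eq:hopf},
$$
\frac{r^2}{4\|X_\xi^r\|_K}\le2\delta_\Omega(w)\lesssim r^2 .
$$
Letting $r\to0$ gives $|c_\xi|\gtrsim1$.
\end{proof}

\section{Boundary Regularity of the Mapping}

\subsection{Strong Pseudoconvexity of the Image}
We write $\partial_v$ for the complex derivative in the direction $v$.

\begin{lemma} \label{L:boot}
On $D$ we have $\ell\circ f\lesssim\delta_D^{1/2}$ and $|f'|\lesssim\delta_D^{(\beta-1)/2}$.
\end{lemma}

\begin{proof}
Suppose that $\ell\circ f\lesssim\delta_D^{s/2}$, where $0<s\le1$ and $s+\beta\ne1$. Work in the coordinates of Section \ref{S:scaling}, and put $F=f\circ A_{\xi,r}$. A fixed neighborhood of $K$ lies in $D_{\xi,r}$, so $|F'|\lesssim r^s$ on $K$. By the definition of $X_\xi$,
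\begin{equation} \label{eq:transport}
F'(y)\,X_\xi^r(y)=r^2\nu_\xi .
\end{equation}
Proposition \ref{P:rate} now gives $|\partial F/\partial y_n|\lesssim r^{s+\beta}$ on $K$. By the Cauchy estimates, the first derivatives of $\partial F/\partial y_n$ at $e_n$ obey the same bound. Write $T=T_\xi$ and $t=r^2$, and let $v$ be a unit vector with $\langle v,T\rangle=0$. At $z=\xi+tT$ we obtain
$$
|\partial_Tf(z)|\lesssim t^{(s+\beta)/2-1},\qquad
|\partial_T\partial_vf(z)|\lesssim t^{(s+\beta-3)/2}.
$$
Integration of the second estimate along the normal gives $|\partial_vf(z)|\lesssim1+t^{(s+\beta-1)/2}$. By (A),
$$
\ell(f(z))\lesssim t\,|\partial_Tf(z)|+t^{1/2}\sup_v|\partial_vf(z)|\lesssim t^{\min(s+\beta,1)/2}.
$$
Finitely many coordinate neighborhoods cover $\partial D$, so we may replace $s$ by $\min(s+\beta,1)$ in our assumption.

By Proposition \ref{P:holder} we can start with $s=\beta$. Since $\beta$ is irrational, the case $s+\beta=1$ never occurs, and we reach $s=1$ after finitely many steps. The estimates above with $s=1$ give the bound for $f'$.
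\end{proof}

\begin{proposition} \label{P:levi}
The domain $\Omega$ is strongly pseudoconvex.
\end{proposition}

\begin{proof}
Let $p\in\partial\Omega$, and center the coordinates of Section \ref{S:scaling} at $\xi=g(p)$. Write $T=T_\xi$, $\nu=\nu_\xi$, $w_t=f(\xi+tT)$ and $h=\langle f-p,\nu\rangle$. By Lemma \ref{L:boot},
\begin{equation} \label{eq:wt}
|w_t-p|\lesssim t^{(1+\beta)/2},
\end{equation}
and $f\circ A_{\xi,r}$ has derivative $O(r)$ on $K$. So $|f-p|\lesssim r$ on $A_{\xi,r}(K)$. Since $\partial\Omega$ is $C^2$,
\begin{equation} \label{eq:reh}
\re h=\delta_\Omega\circ f+O(|f-p|^2).
\end{equation}
With \eqref{eq:hopf}, this shows that the real part of $h\circ A_{\xi,r}$ is $O(r^2)$ on $K$. Hence the derivative of $h\circ A_{\xi,r}$ at $e_n$ is $O(r^2)$.

Take the inner product of \eqref{eq:transport} with $\nu$ at $y=e_n$. By Proposition \ref{P:rate} we get $c_\xi\,\partial_Th(\xi+r^2T)=1+O(r^\beta)$. Therefore $h(\xi+tT)=t/c_\xi+o(t)$. By \eqref{eq:wt} and \eqref{eq:reh}, $\delta_\Omega(w_t)=t/c_\xi+o(t)$. Thus $c_\xi>0$, and $\trho(w_t)\le-ct$ for some $c>0$ and all small $t$.

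Suppose that the Levi form of $\trho$ at $p$ is $\le0$ on a unit complex tangent vector $v$. Choose $q\in\CC$ so that the curve $\chi(\zeta)=\zeta v+q\zeta^2\nu$ cancels the harmonic quadratic term of $\trho$. Then $\trho(p+\chi(\zeta))\le o(|\zeta|^2)$. Fix any $N>0$. For $|\zeta|\le Nt^{1/2}$ we have, by \eqref{eq:wt},
$$
\trho(w_t+\chi(\zeta))=\trho(w_t)+\trho(p+\chi(\zeta))+O(|w_t-p|\,|\zeta|)\le-ct+o(t).
$$
So $\ell(w_t)\ge Nt^{1/2}$ for small $t$. As $N$ is arbitrary, this contradicts Lemma \ref{L:boot}.
\end{proof}

\subsection{Estimates of the Second Derivatives}
We return to the original coordinates, and let $\rho$ be a $C^2$ defining function of $D$. Both domains are now strongly pseudoconvex, so the Hopf lemma gives $\delta_\Omega\circ f\asymp\delta_D$. In this subsection we assume that
\begin{equation} \label{eq:s}
|f'|\lesssim\delta_D^{-s}\quad\text{for some } 0\le s<1/2 .
\end{equation}
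Then $f$ is H\"older continuous with exponent $1-s$, and $|f''|\lesssim\delta_D^{-1-s}$. Put $c_0=\frac14\min_{\partial D}|\partial\rho|$.

\begin{lemma} \label{L:scalar}
Let $z\in D$ be close to $\partial D$, and let $v$ be a unit vector with $|\partial\rho(z)v|\ge c_0$. Put $\delta=\delta_D(z)$ and $u=\partial\trho(f(z))\,\partial_v^2f(z)$. Then
$$
|u|\lesssim\delta^{-2s}\log(1/\delta),\qquad
\Big|\re\Big[\big(\overline{\partial\rho(z)v}\big)^2u\Big]\Big|\lesssim\delta^{-2s}.
$$
\end{lemma}

\begin{proof}
Let $\xi$ be a point of $\partial D$ on the line $z+\CC v$ that is nearest to $z$. Both assertions are unchanged if $v$ is multiplied by a number of modulus one. So we may assume $z=\xi+tv$ with $t>0$, and then $t\asymp\delta$. Since $\xi$ is a nearest point, $\partial\rho(\xi)v$ is real, and it is at most $-c_0/2$. Thus
$$
\rho(\xi+\tau v)=-2|\partial\rho(\xi)v|\re\tau+O(|\tau|^2).
$$
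For a fixed small $b_0>0$, the disc $\psi(\zeta)=\xi+b_0(1-\zeta)v$ therefore lies in $D$, and $|\rho(\psi(e^{i\vartheta}))|\lesssim\vartheta^2$ for $|\vartheta|\le\pi$. We have $z=\psi(1-d)$ with $d=t/b_0\asymp\delta$.

Put $p=f(\xi)$ and $h=\partial\trho(p)(f\circ\psi-p)$. On the unit circle, Taylor's formula gives
$$
|\re h|\lesssim|\trho\circ f\circ\psi|+|f\circ\psi-p|^2\lesssim|\vartheta|^{2-2s}.
$$
By the Schwarz integral formula,
$$
h''(1-d)=\frac2\pi\int_{-\pi}^{\pi}\Gamma(\vartheta)\re h(e^{i\vartheta})\,d\vartheta,
\qquad \Gamma(\vartheta)=\frac{e^{i\vartheta}}{(e^{i\vartheta}-1+d)^3}.
$$
Here $|e^{i\vartheta}-1+d|\asymp d+|\vartheta|$, and
$$
e^{i\vartheta}(e^{-i\vartheta}-1+d)^3=i\vartheta^3+O\big((d+\vartheta^2)(d+|\vartheta|)^2\big).
$$
The leading term is imaginary. Hence
$$
|\Gamma|\lesssim(d+|\vartheta|)^{-3},\qquad
|\re \Gamma|\lesssim(d+\vartheta^2)(d+|\vartheta|)^{-4}.
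$$
Integrating against $|\vartheta|^{2-2s}$, and using $0\le s<1/2$, we obtain
$$
|h''(1-d)|\lesssim d^{-2s}\log(1/d),\qquad|\re h''(1-d)|\lesssim d^{-2s}.
$$
Now $b_0^{-2}h''(1-d)=\partial\trho(p)\,\partial_v^2f(z)$. This differs from $u$ by at most $C|f(z)-p|\,|f''(z)|\lesssim\delta^{-2s}$. Finally, $\partial\rho(z)v$ differs from the real number $\partial\rho(\xi)v$ by $O(\delta)$. Both assertions follow.
\end{proof}

The Levi form of $\Omega$ turns this scalar estimate into an estimate for all of $f''$.

\begin{lemma} \label{L:gain}
If \eqref{eq:s} holds, then $|f''|\lesssim\delta_D^{-1/2-2s}$.
\end{lemma}

\begin{proof}
Fix $p\in\partial\Omega$ and a unit vector $v$ with $|\partial\rho(g(p))v|\ge2c_0$. All estimates will be uniform in $p$ and $v$. Choose unitary coordinates $w$ in the target in which $p=0$ and the inner normal is $e_n$. The map $Y=(\partial_v^2f)\circ g$ is holomorphic on $\Omega$; we write $Y=(Y',Y_n)$ for its components.

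Let $t=r^2$ be small. Let $K_0$ be a closed ball about $e_n$, of fixed radius so small that $\Lambda_r$ maps the concentric ball of twice that radius into $\Omega$, with $\delta_\Omega\asymp t$ on the image. By (A), the derivative of $g\circ\Lambda_r$ is $O(r)$ on $K_0$. By the continuity of $g$, Lemma \ref{L:scalar} applies at $g(w)$ for all $w\in\Lambda_rK_0$. On this set the function
$$
\big(\overline{\partial\rho(g(w))v}\big)^2\trho_n(w)
$$
has modulus $\asymp1$ and varies by $O(r)$. Let $\mu$ be its value at $te_n$. Since $r\log(1/t)$ is bounded, the two estimates of Lemma \ref{L:scalar} give
\begin{equation} \label{eq:real}
\re\Big[\mu\Big(Y_n+\sum_{l<n}\frac{\trho_l}{\trho_n}Y_l\Big)\Big]=O(t^{-2s})
\quad\text{on } \Lambda_rK_0 .
\end{equation}

For $l<n$, the function $\trho_l/\trho_n$ is $C^1$ and vanishes at $0$. So on $K_0$,
$$
\frac{\trho_l}{\trho_n}(\Lambda_ry)=r\sum_{k<n}(P_{lk}y_k+L_{lk}\bar y_k)+o(r),
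\qquad L_{lk}=\frac{\trho_{l\bar k}(0)}{\trho_n(0)},
$$
with constants $P_{lk}$. The error is uniform in $p$, because the second derivatives of $\trho$ are uniformly continuous near $\partial\Omega$. The matrix $(L_{lk})$ has a uniformly bounded inverse, by Proposition \ref{P:levi}. The terms of \eqref{eq:real} that contain $Y_n$ or $P_{lk}$ are pluriharmonic. Hence there is a pluriharmonic function $\Phi$ such that, on $K_0$,
$$
r\re\Big[\mu\sum_{l,k<n}L_{lk}\,\bar y_k\,Y_l(\Lambda_ry)\Big]+\Phi(y)
=O(t^{-2s})+o(r)\sup_{\Lambda_rK_0}|Y| .
$$
For $k<n$, the operator $\partial^2/\partial y_n\partial\bar y_k$ takes the left side to the holomorphic function $\frac12\mu r^3\sum_{l<n}L_{lk}(\partial Y_l/\partial w_n)(\Lambda_ry)$. Integrate this against a fixed smooth function of integral one that is radial about $e_n$ and supported in $K_0$. The mean value property and two integrations by parts give the following. For each $\epsilon>0$ there is $t_\epsilon>0$ such that
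\begin{equation} \label{eq:dY}
\Big|\frac{\partial Y'}{\partial w_n}(te_n)\Big|
\le Ct^{-3/2-2s}+\frac\epsilon t\sup_{\Lambda_rK_0}|Y|\qquad(0<t\le t_\epsilon).
\end{equation}
For the last component we use $\trho_l(te_n)=O(t)$ for $l<n$, the bound $|Y(te_n)|\lesssim t^{-1-s}$, and the first estimate of Lemma \ref{L:scalar}. They give
\begin{equation} \label{eq:Yn}
|Y_n(te_n)|\lesssim t^{-2s}\log(1/t)+t^{-s}\lesssim t^{-1/2-2s}.
\end{equation}

It remains to absorb the last term of \eqref{eq:dY}. For $0<\tau<1$ put
$$
q_\tau(t)=t^{-1/2-2s}\Big(1+\frac\tau t\Big),\qquad
M_\tau=\sup_{w\in\Omega}\frac{|f''(g(w))|}{q_\tau(\delta_\Omega(w))}.
$$
The number $M_\tau$ is finite, since $|f''|\lesssim\delta_D^{-1-s}$. Uniformly in $\tau$, we have $q_\tau(t')\asymp q_\tau(t)$ when $t'\asymp t$, and $\int_t^\infty q_\tau(x)\,dx/x\le2q_\tau(t)$. Integrating \eqref{eq:dY} from $t$ to $t_\epsilon$ and adding \eqref{eq:Yn}, we get
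$$
|Y(te_n)|\le(C_\epsilon+C\epsilon M_\tau)\,q_\tau(t)\qquad(0<t\le t_\epsilon),
$$
where $C$ is independent of $\epsilon$ and $\tau$, and $C_\epsilon$ is independent of $\tau$.

The allowed vectors $v$ include all unit vectors whose inner product with the unit normal at $g(p)$ has modulus at least $1/2$. The values of a quadratic form on this set control its norm. So the same bound, with larger constants, holds for $|f''(g(te_n))|$. Every point of $\Omega$ near the boundary lies on an inner normal, and $f''\circ g$ is bounded where $\delta_\Omega\ge t_\epsilon$. Hence $M_\tau\le C_\epsilon+C\epsilon M_\tau$. We choose $\epsilon$ with $C\epsilon\le1/2$ and let $\tau\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Part (1) follows from Proposition \ref{P:holder}, since the continuous extensions of $f$ and $g$ are inverse to each other. Part (2) is Proposition \ref{P:levi}.

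We turn to (3). By Lemma \ref{L:boot}, the estimate \eqref{eq:s} holds with $s=(1-\beta)/2<1/2$. Suppose that it holds with some $s<1/2$. Apply Lemma \ref{L:gain} and integrate $f''$ along the normals of $D$. If $s>1/4$, we obtain \eqref{eq:s} with $2s-1/2$ in place of $s$, so the distance from $s$ to $1/2$ doubles. If $s=1/4$, we obtain a logarithmic bound, and hence \eqref{eq:s} with $s=1/8$. If $s<1/4$, we find that $f'$ is bounded.

Thus \eqref{eq:s} holds with $s=0$ after finitely many steps. One more application of Lemma \ref{L:gain} gives $|f''|\lesssim\delta_D^{-1/2}$. By the Hardy--Littlewood lemma, $f\in C^{1,1/2}(\overline D)$. Since $\Omega$ is strongly pseudoconvex, we may exchange the two domains, and so $g\in C^{1,1/2}(\overline\Omega)$. \qed

\section{Concluding Remarks}

The loss of half a derivative in Theorem \ref{T:main} is the same as the one found in [KHU] for smoother boundaries. A shear shows that it cannot be reduced.

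\begin{example} \label{E:sharp}
Let $D$ be the ball $\{|z|^2<\re z_n\}$, let $3/2<\gamma<2$, and put
$$
f(z)=(z_1+z_n^\gamma,z_2,\ldots,z_n),\qquad\Omega=f(D).
$$
The function $z_n^\gamma$ extends from the right half-plane to a $C^1$ function on $\CC$. So $f$ extends to a $C^1$ diffeomorphism of $\CC^n$, and $\partial\Omega$ is $C^1$. For $z\in\partial D$, a conormal of $\partial\Omega$ at $f(z)$ is
$$
\big(\bar z_1,\ldots,\bar z_{n-1},\ \bar z_n-\tfrac12-\gamma\,\bar z_1z_n^{\gamma-1}\big).
$$
On $\partial D$ we have $|z_1|^2\le|z_n|$. Hence the first derivatives of $\bar z_1z_n^{\gamma-1}$ along $\partial D \setminus \{0\}$ are $O(|z_n|^{\gamma-3/2})$, and they tend to $0$ at the origin. So the normal of $\partial\Omega$ is $C^1$, which means that $\partial\Omega$ is $C^2$. But $f'$ is not H\"older continuous with any exponent larger than $\gamma-1$, and $\gamma-1$ may be arbitrarily close to $1/2$.
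\end{example}

Part (2) also shows that the domain of [FOW], whose squeezing function tends to $1$, is not biholomorphic to any bounded strongly pseudoconvex domain with $C^2$ boundary.

Lemma \ref{L:km} holds for the ball of any Hilbert space, with the same proof. Elsewhere we have used Montel's theorem for vector-valued maps, and we have not removed this restriction. This suggests a question in the setting of [KMA].

\begin{problem}
Does Theorem \ref{T:main} hold for bounded domains in an infinite dimensional Hilbert space, if the hypotheses on the two boundaries are assumed to hold uniformly?
\end{problem}

\end{document}
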